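\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Claim}{Claim}[Thm]
\newtheorem{Question}{Question}
\newtheorem{Problem}{Problem}
\newenvironment{claimproof}{\par\noindent$\vdash$\ \ }{\hfill$\dashv$\par\medskip}

\newcommand{\chang}{\twoheadrightarrow}
\newcommand{\CC}{\mathrm{CC}}
\newcommand{\KH}{\mathrm{KH}}
\newcommand{\Nt}{\mathrm{Nt}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\restr}{{\restriction}}
\newcommand{\calA}{\mathcal A}
\newcommand{\calB}{\mathcal B}
\newcommand{\calD}{\mathcal D}
\newcommand{\calF}{\mathcal F}
\newcommand{\calH}{\mathcal H}
\newcommand{\calP}{\mathcal P}
\newcommand{\calQ}{\mathcal Q}

\title{\bf On Kurepa families and Chang's Conjecture\\ at singular cardinals}
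\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\mu$ be an uncountable strong limit cardinal of cofinality $\omega$.
We show:

(a) {\it Chang's Conjecture $(\mu^+,\mu)\chang(\aleph_1,\aleph_0)$ holds if and
only if among any $\mu^+$ countable subsets of $\mu$ there are uncountably many
whose union is countable.}

(b) {\it There is a family of $\mu^+$ countable subsets of $\mu$ which has at most
$|A|^+$ traces on each infinite set $A$.}

(c) {\it For $\mu=\aleph_\omega$, Kurepa's Hypothesis at $\mu$ is equivalent to the
negation of $(\aleph_{\omega+1},\aleph_\omega)\chang(\aleph_1,\aleph_0)$.}

(d) {\it If $2^\mu=\mu^+$, then $([\mu]^{\aleph_0},\subseteq)$ has a cofinal
subordering with the weak Freese-Nation property exactly when
$(\mu^+,\mu)\chang(\aleph_1,\aleph_0)$ fails. The Noetherian type of the
$G_\delta$-topology on ${}^\mu2$ is $\aleph_1$ in this case, and $\aleph_2$
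otherwise.}
\medskip

Thus several known consequences of Chang's Conjecture for $\aleph_\omega$ are
equivalent to it. Under the stated cardinal arithmetic, (d) lowers the bound
$\aleph_4$ of Kojman, Milovich and Spadaro to its optimal value.
\end{abstract}

\section{Introduction}

The {\it traces} of a family $\calF$ on a set $A$ are the members of
$\calF\restr A=\{a\cap A:a\in\calF\}$. For an uncountable cardinal $\mu$,
{\it Kurepa's Hypothesis at $\mu$} is the statement
\begin{quote}
$\KH_\mu$: There is $\calF\subseteq\calP(\mu)$ of cardinality $\mu^+$ such that
$|\calF\restr A|\leq|A|$ for every infinite $A\subseteq\mu$ with $|A|<\mu$.
\end{quote}
A family of countable sets is {\it locally countable} (or {\it sparse}) if each
countable set includes only countably many of its members.

For infinite cardinals $\rho<\mu$ we write $\CC(\mu,\rho)$ for Chang's Conjecture
$(\mu^+,\mu)\chang(\rho^+,\rho)$. It says that every structure on $\mu^+$ in a
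countable language has an elementary substructure $X$ with $|X|=\rho^+$ and
$|X\cap\mu|=\rho$. Levinski, Magidor and Shelah \cite{LMS} obtained a model of
GCH and $\CC(\aleph_\omega,\aleph_0)$ from large cardinals.

This instance of Chang's Conjecture is the standard tool for showing that a
construction which works below $\aleph_\omega$ cannot be continued at
$\aleph_\omega$. An example is the {\it weak Freese-Nation property} of a partial
ordering $P$: one asks for countable sets $f(p)\subseteq P$, for $p\in P$, such
that $f(p)\cap f(q)$ meets the interval $[p,q]$ whenever $p\leq q$. Fuchino and
Soukup \cite[Section 4]{FS} used $\CC(\aleph_\omega,\aleph_0)$ to show that GCH
does not imply this property for $([\aleph_\omega]^{\aleph_0},\subseteq)$.
Fuchino, Geschke, Shelah and Soukup \cite[Section 6]{FGSS} did the same for the
Cohen algebra on $\aleph_\omega$ generators. The conjecture also excludes locally
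countable cofinal families in $[\aleph_\omega]^{\aleph_0}$ (Soukup \cite{So}), and
it refutes $\KH_{\aleph_\omega}$. In this way Golshani \cite{Go} answered
questions of Erd\H os and Hajnal and of Todorcevic. In the other direction,
locally countable families of size $\aleph_{\omega+1}$ can be constructed from
$\Box_{\aleph_\omega}$; see \cite{To} and \cite[Section 3]{KMS}.

There is a wide gap between a square principle and the mere failure of Chang's
Conjecture. So one is led to ask:

\begin{Question}\label{q:converse}
Is Chang's Conjecture necessary for these applications? In particular, does the
failure of $\CC(\aleph_\omega,\aleph_0)$ imply $\KH_{\aleph_\omega}$?
\end{Question}

The corresponding implication at $\aleph_1$ is not provable: an inaccessible
cardinal in $L$ suffices to force the failure of $\KH_{\aleph_1}$, whereas
$\CC(\aleph_1,\aleph_0)$ implies that $0^\#$ exists (see \cite{Je}). We show that
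the implication does hold at $\aleph_\omega$ if this cardinal is a strong limit,
and hence under GCH. See Theorem \ref{equivalence} and Corollary \ref{kurepa}, and
Theorem \ref{wfn} for the weak Freese-Nation property.

A second question concerns what can be constructed when Chang's Conjecture holds.
By pcf theory, Kojman, Milovich and Spadaro \cite{KMS} found in ZFC a cofinal
family in $[\aleph_\omega]^{\aleph_0}$ with fewer than $\aleph_4$ members inside
any countable set. They concluded that the Noetherian type of the
$G_\delta$-topology on ${}^{\aleph_\omega}2$ is at most $\aleph_4$. The bound
drops to $\aleph_2$ under Martin's Maximum \cite{KMS}, and trivially under CH.

\begin{Question}\label{q:bound}
Can $\aleph_4$ be replaced by $\aleph_2$ without CH or forcing axioms?
\end{Question}

Theorems \ref{bound} and \ref{noether} give a positive answer whenever
$\aleph_\omega$ is a strong limit and $2^{\aleph_\omega}=\aleph_{\omega+1}$. By
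\cite{So}, no smaller bound is possible.

Both answers come from one family $\calA$, defined in Section \ref{construction}.
We cut each ordinal $y<\mu^+$ into countably many small pieces and record the
isomorphism types of these pieces. The type of a piece also records which of its
points share a type, at every level. As a result, if a model $N$ contains the
types of $y$, then each of them determines which points of its piece have all
their types in $N$. No square principle or pcf theory is used.

We need the strong limit assumption to count the types, and we have not been able
to remove it.

\begin{Problem}
Does the failure of $\CC(\aleph_\omega,\aleph_0)$ imply $\KH_{\aleph_\omega}$ when
$\aleph_\omega$ is not a strong limit?
\end{Problem}

Our result on the weak Freese-Nation property concerns cofinal suborderings. It
leaves the following open.

\begin{Problem}
Assume GCH and the failure of $\CC(\aleph_\omega,\aleph_0)$. Must the whole of
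$([\aleph_\omega]^{\aleph_0},\subseteq)$, or the Cohen algebra on $\aleph_\omega$
generators, have the weak Freese-Nation property?
\end{Problem}

Throughout, $c$ is a fixed function from $\{(x,y):x<y<\mu^+\}$ to $\mu$ such that
$c(\cdot,y)$ is one-to-one for each $y$. The next proposition collects standard
facts. Parts (b) and (c) are the arguments behind \cite{So} and \cite{Go}.

\begin{Prop}\label{basic}
Let $\rho<\mu$ be infinite cardinals.

{\rm(a)} $\CC(\mu,\rho)$ holds if and only if for every
$F:(\mu^+)^{<\omega}\to\mu$ there is $X\subseteq\mu^+$ of cardinality $\rho^+$
with $|F[X^{<\omega}]|\leq\rho$.

{\rm(b)} If $\CC(\mu,\rho)$ holds and $b_y$, $y<\mu^+$, are countable subsets of
$\mu$, then some $A\in[\mu]^\rho$ includes $b_y$ for $\rho^+$ many $y$.

{\rm(c)} If $\CC(\mu,\rho)$ holds and $\calF\subseteq\calP(\mu)$ has cardinality
$\mu^+$, then $|\calF\restr A|>\rho$ for some $A\in[\mu]^\rho$.
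\end{Prop}

\begin{proof}
(a) For the forward direction, put the restrictions of $F$ to $k$-tuples,
$k<\omega$, into the structure. For the converse, expand a given structure by $c$
and by Skolem functions. List its terms as $\tau_k(v_0,\ldots,v_{k-1})$, $k\geq1$,
allowing dummy variables. Let $F(x_0,\ldots,x_{k-1})$ be
$\tau_k(x_0,\ldots,x_{k-1})$ if this value is below $\mu$, and $0$ otherwise. If
$X$ is as stated, its Skolem hull $B$ satisfies $|B|=\rho^+$ and
$|B\cap\mu|\leq\rho$. Take $y\in X$ with $|X\cap y|=\rho$. Then $c(\cdot,y)$ shows
that $|B\cap\mu|\geq\rho$.

(b) Use a structure with countably many unary functions which list the elements of
$b_y$, and let $A=X\cap\mu$.

(c) Enumerate $\calF$ as $\{b_y:y<\mu^+\}$ without repetition. Use a structure
with the function $(x,y)\mapsto\min(b_x\mathbin{\triangle}b_y)$, and let
$A=X\cap\mu$.
\end{proof}

\section{$t_n(y)$ and $\calA$}\label{construction}

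From now on $\mu$ is an uncountable strong limit cardinal of cofinality $\omega$,
and $\langle\kappa_n:n<\omega\rangle$ is an increasing sequence of infinite
cardinals with supremum $\mu$. For each infinite cardinal $\rho<\mu$ fix
$F_\rho:(\mu^+)^{<\omega}\to\mu$. If $\CC(\mu,\rho)$ fails, we choose $F_\rho$ to
be a counterexample to the condition in Proposition \ref{basic}(a).

For $y<\mu^+$ and $n<\omega$ let
\[ I(y)=\{c(x,y):x<y\},\qquad I_n(y)=I(y)\cap\kappa_n. \]
For $i\in I(y)$ let $y[i]$ be the unique $x<y$ with $c(x,y)=i$.

By recursion on $y$, and for fixed $y$ by recursion on $n$, we define the
{\it $n$-th type of $y$},
\[ t_n(y)=(s,I,\lhd,e,G,h,r), \]
as follows.
\begin{itemize}
\item[(t1)] $s=\langle t_m(y):m<n\rangle$.
\item[(t2)] $I=I_n(y)$, and $i\lhd j$ if and only if $y[i]<y[j]$, for $i,j\in I$.
\item[(t3)] $e(i,j)=c(y[i],y[j])$. This is defined just when $i\lhd j$ and the
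value is below $\kappa_n$.
\item[(t4)] $G(\rho,\langle i_0,\ldots,i_{k-1}\rangle)
=F_\rho(y[i_0],\ldots,y[i_{k-1}])$. This is defined just when $\rho\leq\kappa_n$
is an infinite cardinal, $i_0,\ldots,i_{k-1}\in I$, and the value is below
$\kappa_n$.
\item[(t5)] $h(i)=t_n(y[i])$ for $i\in I$.
\item[(t6)] For $m<\omega$ and $i\in I$, $r(m,i)$ is the least ordinal $j\in I(y)$
such that $t_m(y[j])=t_m(y[i])$.
\end{itemize}
It is essential that $m$ in (t6) ranges over all of $\omega$. This does not make
the type large: since $r(m,i)\leq i$, the function $r$ maps $\omega\times I$ into
$I$.

By induction, $t_n(y)$ belongs to the set $\calH(\kappa_n^+)$ of sets of
hereditary cardinality at most $\kappa_n$. Since $\mu$ is a strong limit,
$H=\bigcup_{n<\omega}\calH(\kappa_n^+)$ has cardinality $\mu$. Let
\[ a_y=\{t_n(y):n<\omega\},\qquad \calA=\{a_y:y<\mu^+\}. \]

By (t1), $t_n(y)$ determines $n$ and all $t_m(y)$ with $m<n$. So each $a_y$ is
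infinite. If $a_x\cap a_y$ is infinite, then $t_n(x)=t_n(y)$ for all $n$, and
hence $x=y$, because the union of the orderings in (t2) has order type $y$. Thus
$\calA$ is an almost disjoint family of $\mu^+$ countable subsets of $H$. When
convenient, we transfer it to $\mu$ by a bijection.

Let $\chi$ be a sufficiently large regular cardinal. For $N\prec\calH(\chi)$ put
\[ S(N)=\{y<\mu^+:a_y\subseteq N\}. \]
By (t1), $y\in S(N)$ as soon as $a_y\cap N$ is infinite. Counting finite and
infinite traces separately, we get
\begin{equation}\label{count}
|\calA\restr A|\leq|A|+|S(N)|\quad\mbox{for every infinite }A\subseteq H\cap N.
\end{equation}

\begin{Lemma}\label{key}
Suppose that $N\prec\calH(\chi)$, $y\in S(N)$ and
$t=t_n(y)=(s,I,\lhd,e,G,h,r)$. Then
\[ \{i\in I:y[i]\in S(N)\}=\{i\in I:r(m,i)\in N\mbox{ for all }m<\omega\}. \]
In particular, this set depends only on $t$ and $N$, and not on $y$.
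\end{Lemma}

\begin{proof}
Fix $i\in I$ and $m<\omega$. It suffices to show that $t_m(y[i])\in N$ if and only
if $r(m,i)\in N$.

Let $k=\max\{m,n\}$, and define $g$ on $I_k(y)$ by $g(j)=t_m(y[j])$. By (t5) and
(t1), $g$ is definable from $t_k(y)$ and $m$. Hence $g\in N$. Since
$r(m,i)\leq i<\kappa_k$, we have
\[ r(m,i)=\min\{j\in\dom(g):g(j)=g(i)\}. \]
So $g(i)\in N$ implies $r(m,i)\in N$. The converse follows from $g(i)=g(r(m,i))$.
\end{proof}

We denote the set in Lemma \ref{key} by $I_N(t)$.

\section{Chang's Conjecture}\label{chang}

\begin{Thm}\label{main}
Let $\rho<\mu$ be an infinite cardinal. Then $\CC(\mu,\rho)$ holds if and only if
$|\calA\restr A|>\rho$ for some $A\in[H]^\rho$.
\end{Thm}

\begin{proof}
One direction is Proposition \ref{basic}(c). For the other, suppose that
$|A|=\rho$ and $|\calA\restr A|>\rho$. Take $N\prec\calH(\chi)$ of cardinality
$\rho$ with $A\subseteq N$. By (\ref{count}), $|S(N)|>\rho$. Let $X$ be the
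initial segment of $S(N)$ of order type $\rho^+$, and let
\[ T=\{t_n(y):y\in X,\ n<\omega\},\qquad J=\bigcup_{t\in T}I_N(t). \]
As $T\subseteq N$, we have $|T|\leq\rho$.

\begin{Claim}
$|J|\leq\rho$, and $c(x,y)\in J$ for all $x<y$ in $X$.
\end{Claim}
\begin{claimproof}
Given $t\in T$, choose $y\in X$ and $n$ with $t=t_n(y)$. The map $i\mapsto y[i]$
sends $I_N(t)$ one-to-one into $S(N)\cap y$. This set has cardinality at most
$\rho$, by the choice of $X$. Hence $|J|\leq\rho$. If $x<y$ are in $X$ and
$c(x,y)<\kappa_n$, then $c(x,y)\in I_N(t_n(y))$ by Lemma \ref{key}.
\end{claimproof}

Now let $x_0,\ldots,x_{k-1}\in X$. Choose $y\in X$ above them, and put
$i_l=c(x_l,y)\in J$ for $l<k$. If $n$ is large enough and $G$ is the component of
$t_n(y)$ given by (t4), then
\[ F_\rho(x_0,\ldots,x_{k-1})=G(\rho,\langle i_0,\ldots,i_{k-1}\rangle). \]
So each value of $F_\rho$ on $X^{<\omega}$ is determined by a member of $T$ and a
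member of $J^{<\omega}$. It follows that $|F_\rho[X^{<\omega}]|\leq\rho$. By the
choice of $F_\rho$, this is possible only if $\CC(\mu,\rho)$ holds.
\end{proof}

We spell out the case $\rho=\aleph_0$. Recall that a map between directed sets is
{\it Tukey} if it sends unbounded sets to unbounded sets. Two directed sets are
{\it Tukey equivalent} if there are Tukey maps in both directions.

\begin{Thm}\label{equivalence}
The following statements are equivalent.

{\rm(a)} $(\mu^+,\mu)\chang(\aleph_1,\aleph_0)$.

{\rm(b)} For every coloring of $[\mu^+]^2$ with $\mu$ colors, some uncountable set
gets only countably many colors.

{\rm(c)} Every family of $\mu^+$ subsets of $\mu$ has uncountably many traces on
some countable set.

{\rm(d)} No subfamily of $[\mu]^{\aleph_0}$ of cardinality $\mu^+$ is locally
countable.

{\rm(e)} Every metric space of weight at most $\mu$ with more than $\mu$ points
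has an uncountable separable subspace.

{\rm(f)} $([\mu]^{\aleph_0},\subseteq)$ and $([\mu^+]^{\aleph_0},\subseteq)$ are
not Tukey equivalent.
\end{Thm}

\begin{proof}
(a)$\Rightarrow$(b) is clear. For (b)$\Rightarrow$(c), color a pair of distinct
members of the family by the least element of their symmetric difference. Each of
(c) and (d), applied to $\calA$, gives (a) by Theorem \ref{main}.

(a)$\Rightarrow$(e): Fix a dense set of size at most $\mu$. Each point lies in the
closure of a countable subset of it. By Proposition \ref{basic}(b), uncountably
many points lie in the closure of a single countable set.

(a)$\Rightarrow$(f): Let $\varphi:[\mu^+]^{\aleph_0}\to[\mu]^{\aleph_0}$. By
Proposition \ref{basic}(b) there is an uncountable $X\subseteq\mu^+$ such that
$\{\varphi(\omega\cup\{y\}):y\in X\}$ is bounded. So $\varphi$ is not Tukey.

Finally, suppose that (d) fails, as witnessed by distinct sets $b_y$, $y<\mu^+$.
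Choose an enumeration of each $b_y$. These enumerations form a subspace of size
$\mu^+$ of the metric space ${}^\omega\mu$, where $\mu$ is discrete. Every
separable subspace of it lies in ${}^\omega A$ for a countable $A$, and is
therefore countable. So (e) fails. Also, $u\mapsto\bigcup_{y\in u}b_y$ is a Tukey
map from $[\mu^+]^{\aleph_0}$ to $[\mu]^{\aleph_0}$, and the inclusion is a Tukey
map in the other direction. So (f) fails.
\end{proof}

It follows that proper forcing which preserves $\mu$ and $\mu^+$ cannot introduce
this instance of Chang's Conjecture. More generally:

\begin{Cor}
Let $W\supseteq V$ be a model of {\rm ZFC} with the same ordinals, in which $\mu$
and $(\mu^+)^V$ are cardinals. Suppose that every countable set of ordinals in $W$
is included in a set which is countable in $V$. If $\CC(\mu,\aleph_0)$ holds in
$W$, then it holds in $V$.
\end{Cor}

\begin{proof}
If it fails in $V$, then $V$ has a locally countable subfamily of
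$[\mu]^{\aleph_0}$ of size $\mu^+$. This family remains locally countable in $W$.
Now apply Proposition \ref{basic}(b) in $W$; it needs no assumption on cardinal
arithmetic.
\end{proof}

\section{The number of traces}\label{traces}

In this section we show that $\calA$ never has more than $|A|^+$ traces on an
infinite set $A$. The counting in Theorem \ref{main} does not suffice for this,
since beyond the first $\rho^+$ elements of $S(N)$ the sets $I_N(t)$ may have
cardinality greater than $\rho$. We first isolate the combinatorial fact that
replaces it.

An {\it indexing} of a set $S$ of ordinals is a function $d$ on
$\{(x,y)\in S^2:x<y\}$ such that each $d(\cdot,y)$ is one-to-one. A {\it chart} is
a triple $p=(I_p,<_p,d_p)$, where $<_p$ well-orders the set $I_p$ and $d_p$ is a
function defined on some of the pairs $(i,j)$ with $i<_pj$. We write
$p\sqsubseteq q$ if each component of $p$ is included in the corresponding
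component of $q$. Unions of charts are taken componentwise.

Given an indexing $d$ of $S$, the {\it full chart} of $y\in S$ is the copy of
$(S\cap y,<,d)$ under the map $d(\cdot,y)$. That is, it is the chart $p$ with
$I_p=\{d(x,y):x\in S\cap y\}$ such that, for all $x<z$ in $S\cap y$,
\[ d(x,y)<_pd(z,y)\quad\mbox{and}\quad d_p(d(x,y),d(z,y))=d(x,z). \]
A set $\calP$ of charts is an {\it atlas} for $d$ if the full chart of each
$y\in S$ is the union of a $\sqsubseteq$-increasing sequence
$\langle p^y_n:n<\omega\rangle$ of members of $\calP$.

\begin{Prop}\label{atlas}
Let $\rho$ be an infinite cardinal. If a set $S$ of ordinals has an indexing with
an atlas of cardinality at most $\rho$, then $|S|\leq\rho^+$.
\end{Prop}

\begin{proof}
Suppose not. Full charts are unchanged if we pass to an initial segment of $S$ or
to an order isomorphic copy. So we may assume that $S$ is the ordinal
$\theta=\rho^{++}$. Fix $d$, $\calP$ and the sequences
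$\langle p^y_n:n<\omega\rangle$.

\begin{Claim}\label{ladder}
There is a set $J$ with $|J|\leq\rho$ such that $\{x<y:d(x,y)\in J\}$ is unbounded
in $y$ for every $y<\theta$ of cofinality $\omega$.
\end{Claim}
\begin{claimproof}
For each $p\in\calP$ such that $(I_p,<_p)$ has a countable cofinal subset, put the
elements of one such subset into $J$. For each pair $p\sqsubseteq q$ in $\calP$
such that $I_p$ has an upper bound in $(I_q,<_q)$, put one such bound into $J$.

Let $\cf(y)=\omega$ and $\alpha<y$. Choose $p=p^y_n$ with $d(\alpha,y)\in I_p$,
and let $K=\{x<y:d(x,y)\in I_p\}$. If $K$ is unbounded in $y$, then $(I_p,<_p)$
has cofinality $\omega$, and so $J$ includes a cofinal subset of it. Otherwise
take an upper bound $z<y$ of $K$ and $q=p^y_m$, $m\geq n$, with $d(z,y)\in I_q$.
Then $J$ contains an upper bound of $I_p$ in $(I_q,<_q)$. In both cases there is
$x$ with $\alpha\leq x<y$ and $d(x,y)\in J$.
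\end{claimproof}

For $\gamma\leq\theta$ consider the statement
\begin{quote}
$(*)_\gamma$\quad $|\{d(x,z):x<z<\gamma\}|\leq\rho$ for each fixed $x<\gamma$.
\end{quote}

\begin{Claim}\label{uniform}
Suppose that $\gamma\leq\theta$, $\cf(\gamma)>\rho$, and $(*)_y$ holds for all
$y<\gamma$. Then there are an unbounded $X\subseteq\gamma$ and a set $R$ with
$|R|\leq\rho$ such that $d(x,z)\in R$ whenever $x\in X$ and $x<z<\gamma$.
\end{Claim}
\begin{claimproof}
Let $\calQ=\{p^y_n:y<\gamma,\ n<\omega\}$ and
\[ R=\{d_p(i,j):p\in\calQ,\ i\in J,\ (i,j)\in\dom(d_p)\}. \]
Fix $p\in\calQ$ and $i\in J\cap I_p$. Choose $y<\gamma$ and $n$ with $p=p^y_n$,
and let $i=d(x,y)$. All the values $d_p(i,j)$ lie in $\{d(x,z):x<z<y\}$, so by
$(*)_y$ there are at most $\rho$ of them. As $|\calQ|,|J|\leq\rho$, we get
$|R|\leq\rho$. Since the charts $p^y_n$ exhaust the full chart of $y$,
\begin{equation}\label{between}
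x<z<y<\gamma\ \mbox{ and }\ d(x,y)\in J\quad\mbox{imply}\quad d(x,z)\in R.
\end{equation}

Let $X$ be the set of $x<\gamma$ such that $d(x,z)\in R$ for all $z$ with
$x<z<\gamma$. Given $\alpha<\gamma$, we find an element of $X$ above $\alpha$. Let
\[ E=\{y:\alpha<y<\gamma,\ \cf(y)=\omega\}. \]
For $y\in E$, use Claim \ref{ladder} to pick $x_y$ with $\alpha<x_y<y$ and
$d(x_y,y)\in J$.

There is $z<\gamma$ such that $E'=\{y\in E:x_y<z<y\}$ is unbounded in $\gamma$.
Indeed, otherwise we could choose $\alpha<z_0<z_1<\cdots<\gamma$ so that $y\in E$
and $x_y<z_n$ imply $y<z_{n+1}$. Then $y=\sup_nz_n$ belongs to $E$, and $x_y<z_n$
for some $n$, a contradiction.

By (\ref{between}), $d(x_y,z)\in R$ for all $y\in E'$. Since $d(\cdot,z)$ is
one-to-one, $x_y$ takes at most $\rho$ values on $E'$. As $\cf(\gamma)>\rho$, some
$x$ equals $x_y$ for unboundedly many $y$. By (\ref{between}) again, $x\in X$.
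\end{claimproof}

\begin{Claim}\label{star}
$(*)_\gamma$ holds for all $\gamma\leq\theta$.
\end{Claim}
\begin{claimproof}
We use induction on $\gamma$. The step is immediate if $\gamma$ is $0$, a
successor, or a limit of cofinality at most $\rho$. Otherwise take $X$ and $R$
from Claim \ref{uniform}. Let $\alpha<\gamma$ and fix $x\in X$ above $\alpha$. By
$(*)_{x+1}$, there are at most $\rho$ values $d(\alpha,z)$ with $z\leq x$.

Suppose that $x<z<\gamma$. Then $j=d(x,z)$ belongs to $R$. Choose $p=p^z_n$ with
$(d(\alpha,z),j)\in\dom(d_p)$. The partial function $d_p(\cdot,j)$ is one-to-one,
because $d(\cdot,x)$ is. So $d(\alpha,z)$ is the unique $i$ with
\[ d_p(i,j)=d(\alpha,x). \]
Hence $d(\alpha,z)$ is determined by the pair $(p,j)\in\calP\times R$, and there
are at most $\rho$ such pairs.
\end{claimproof}

By Claim \ref{star}, we can apply Claim \ref{uniform} to $\gamma=\theta$. Choose
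$z<\theta$ with $|X\cap z|=\rho^+$. Then $d(\cdot,z)$ maps $X\cap z$ one-to-one
into $R$, although $|R|\leq\rho$. This contradiction proves the proposition.
\end{proof}

\begin{Thm}\label{bound}
Let $A\subseteq H$ have infinite cardinality $\rho$. Then
$|\calA\restr A|\leq\rho^+$. If $\cf(\rho)>\omega$, then
$|\calA\restr A|\leq\rho$.
\end{Thm}

\begin{proof}
Take $N\prec\calH(\chi)$ of cardinality $\rho$ with $A\subseteq N$. The
restriction of $c$ is an indexing of $S(N)$. For $y\in S(N)$ and
$t=t_n(y)=(s,I,\lhd,e,G,h,r)$, let $p(t)$ be the chart consisting of $I_N(t)$ and
the restrictions of $\lhd$ and $e$ to pairs from $I_N(t)$. By Lemma \ref{key},
$p(t)$ depends only on $t$, and
\[ I_N(t_n(y))=\{c(x,y):x\in S(N)\cap y\}\cap\kappa_n. \]
Together with (t2) and (t3), this shows that the charts $p(t_n(y))$, $n<\omega$,
increase to the full chart of $y$. All the types involved are elements of $N$, so
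the charts $p(t)$ form an atlas of cardinality at most $\rho$. Proposition
\ref{atlas} gives $|S(N)|\leq\rho^+$, and the first assertion follows from
(\ref{count}).

If $\cf(\rho)>\omega$, write $A$ as the union of an increasing sequence of
infinite sets $A_\xi$, $\xi<\cf(\rho)$, each of cardinality less than $\rho$.
Every trace of $\calA$ on $A$ is countable, and hence is a trace on some $A_\xi$.
By the first assertion, $|\calA\restr A_\xi|\leq|A_\xi|^+\leq\rho$ for each $\xi$.
So $|\calA\restr A|\leq\rho$.
\end{proof}

\begin{Cor}\label{kurepa}
$\KH_\mu$ holds if and only if $\CC(\mu,\rho)$ fails for every cardinal $\rho<\mu$
of cofinality $\omega$. In particular, if $\aleph_\omega$ is a strong limit, then
exactly one of
\[ \KH_{\aleph_\omega}\qquad\mbox{and}\qquad
(\aleph_{\omega+1},\aleph_\omega)\chang(\aleph_1,\aleph_0) \]
is true.
\end{Cor}

\begin{proof}
Each $\CC(\mu,\rho)$ refutes $\KH_\mu$, by Proposition \ref{basic}(c). If all the
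stated instances fail, then $\calA$ witnesses $\KH_\mu$: use Theorem \ref{main}
when $\cf(|A|)=\omega$ and Theorem \ref{bound} otherwise.
\end{proof}

\section{Cofinal families and the weak Freese-Nation property}\label{cofinal}

In this section we assume in addition that $2^\mu=\mu^+$, and we regard $\calA$ as
a family of subsets of $\mu$. Enumerate $[\mu]^{\aleph_0}$ as $\{b_y:y<\mu^+\}$
and let
\[ \calA^*=\{a_y\cup b_y:y<\mu^+\}. \]
This family is cofinal in $[\mu]^{\aleph_0}$. If a countable set $A$ includes
$a_y\cup b_y$, then $a_y\in\calA\restr A$. So Theorems \ref{main} and \ref{bound}
give:

\begin{Lemma}\label{astar}
Every countable set includes at most $\aleph_1$ members of $\calA^*$. If
$\CC(\mu,\aleph_0)$ fails, then $\calA^*$ is locally countable.\qed
\end{Lemma}

We also use the standard fact that no family of at most $\mu$ countable sets is
cofinal in $[\mu]^{\aleph_0}$. To see it, write the family as
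$\bigcup_n\calF_n$ with $|\calF_n|\leq\kappa_n$, and pick a point of
$\mu\setminus\bigcup\calF_n$ for each $n$.

\begin{Thm}\label{wfn}
If $2^\mu=\mu^+$, the following statements are equivalent.

{\rm(a)} $(\mu^+,\mu)\chang(\aleph_1,\aleph_0)$ fails.

{\rm(b)} $[\mu]^{\aleph_0}$ has a locally countable cofinal subfamily.

{\rm(c)} Some cofinal subordering of $([\mu]^{\aleph_0},\subseteq)$ has the weak
Freese-Nation property.
\end{Thm}

\begin{proof}
(a)$\Rightarrow$(b) is Lemma \ref{astar}. For (b)$\Rightarrow$(c), let $f(u)$ be
the set of all members of the family which are included in $u$.

(c)$\Rightarrow$(a) is a variant of the argument in \cite[Section 4]{FS}. Let $f$
witness the weak Freese-Nation property of a cofinal family $\calD$, and enumerate
$\calD$ as $\{u_y:y<\mu^+\}$ without repetition. For each $y$, the family
$\{u_x:x<y\}$ is not cofinal. So we can choose $g(y)<\mu^+$ such that
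$u_{g(y)}\not\subseteq u_x$ for all $x<y$.

Suppose that $\CC(\mu,\aleph_0)$ holds. Then there is $X\subseteq\mu^+$ of
cardinality $\aleph_1$, closed under $c$ and $g$, such that $X\cap\mu$ is
countable and, for each $y\in X$, the countable sets $u_y$ and
$\{x:u_x\in f(u_y)\}$ are included in $X$. Closure under $c$ implies that $X$ has
order type $\omega_1$.

Take $u\in\calD$ with $X\cap\mu\subseteq u$. Choose $y\in X$ above the countable
set $\{x\in X:u_x\in f(u)\}$. Since $u_{g(y)}\subseteq u$, there is
$u_x\in f(u_{g(y)})\cap f(u)$ with $u_{g(y)}\subseteq u_x$. Then $x\in X$, and
hence $x<y$. This contradicts the choice of $g(y)$.
\end{proof}

The {\it Noetherian type} $\Nt(Z)$ of a space $Z$ is the least infinite cardinal
$\kappa$ such that $Z$ has a base of non-empty sets in which each member is
included in fewer than $\kappa$ members. Let $({}^\mu2)_\delta$ be the Cantor cube
with the $G_\delta$-topology. Its basic open sets are
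$[\sigma]=\{v\in{}^\mu2:\sigma\subseteq v\}$, for countable partial functions
$\sigma$ from $\mu$ to $2$. The lower bounds in the next theorem are known (see
\cite{So} and \cite{KMS}); we include their short proof.

\begin{Thm}\label{noether}
If $2^\mu=\mu^+$, then
\[ \Nt(({}^\mu2)_\delta)=
\begin{cases}
\aleph_2&\mbox{if }(\mu^+,\mu)\chang(\aleph_1,\aleph_0),\\
\aleph_1&\mbox{otherwise.}
\end{cases} \]
\end{Thm}

\begin{proof}
The sets $[\sigma]$ with $\dom(\sigma)\in\calA^*$ form a base, and
$[\sigma]\subseteq[\tau]$ holds just when $\tau$ is a restriction of $\sigma$. So
both upper bounds follow from Lemma \ref{astar}.

For the lower bounds, let $\calB$ be any base. Fix a point $v$, and let $\calB_v$
be the set of members of $\calB$ containing $v$. For $U\in\calB_v$ choose
$w_U\in[\mu]^{\aleph_0}$ with $[v\restr w_U]\subseteq U$. The sets $w_U$ are
cofinal in $[\mu]^{\aleph_0}$, so $|\calB_v|\geq\mu^+$. The intersection of
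countably many members of $\calB_v$ is open and non-empty, and thus includes a
member of $\calB$. Hence the Noetherian type is at least $\aleph_1$.

If $\CC(\mu,\aleph_0)$ holds, Proposition \ref{basic}(b) gives a countable set $A$
which includes $w_U$ for uncountably many $U\in\calB_v$. A member of $\calB$
inside $[v\restr A]$ is included in all of these $U$. Hence the Noetherian type is
at least $\aleph_2$.
\end{proof}

\begin{thebibliography}{9}

\bibitem{FGSS}
S.~Fuchino, S.~Geschke, S.~Shelah and L.~Soukup, On the weak Freese-Nation
property of complete Boolean algebras, Annals of Pure and Applied Logic 110
(2001), 89--105.

\bibitem{FS}
S.~Fuchino and L.~Soukup, More set-theory around the weak Freese-Nation property,
Fundamenta Mathematicae 154 (1997), 159--176.

\bibitem{Go}
M.~Golshani, The generalized Kurepa hypothesis at singular cardinals,
arXiv:1712.02487.

\bibitem{Je}
T.~Jech, {\it Set Theory}, third edition, Springer (2003).

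\bibitem{KMS}
M.~Kojman, D.~Milovich and S.~Spadaro, Noetherian type in topological products,
Israel Journal of Mathematics 202 (2014), 195--225.

\bibitem{LMS}
J.-P.~Levinski, M.~Magidor and S.~Shelah, Chang's conjecture for $\aleph_\omega$,
Israel Journal of Mathematics 69 (1990), 161--172.

\bibitem{So}
L.~Soukup, A note on Noetherian type of spaces, arXiv:1003.3189.

\bibitem{To}
S.~Todorcevic, {\it Walks on Ordinals and Their Characteristics}, Progress in
Mathematics 263, Birkh\"auser (2007).

\end{thebibliography}
\end{document}
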